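\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\pf}{\medskip\noindent{\sl Proof}. }
\newcommand{\pfof}[1]{\medskip\noindent{\sl Proof of #1}. }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Optimality of the Hashin--Shtrikman Bounds for Three-Phase Composites in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, in every dimension $d\ge2$, when the Hashin--Shtrikman bounds on the conductivity of a three-phase composite are optimal. This happens exactly when the volume fractions satisfy $m_1\ge\rho\,(m_2^{1/d}-m_2)$, where $\rho$ is an explicit function of the conductivities. Arbitrary measurable microstructures and all their limits are allowed. More generally, we find all the effective tensors, isotropic or not, which lie on the Hashin--Shtrikman trace bounds. The same threshold is shown to hold for the elastic bulk modulus. The proofs rest on a maximum principle for the Hessian of the Newtonian potential which needs no regularity of the phases and is stable under errors in $L^2$.
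\end{abstract}

\section{Introduction and statements of results}

A basic question about a bound in the theory of composites is whether it can be improved. Hashin and Shtrikman \cite{HS62,HS63} bounded the conductivity and the bulk modulus of an isotropic composite in terms of the moduli and the volume fractions of its phases. For two phases their bounds are attained by coated spheres. For three phases they cannot always be optimal, since they continue to depend on the extreme phase when its volume fraction tends to zero.

One is thus led to two problems.

\medskip\noindent{\bf Isotropic attainability problem}. For which moduli and volume fractions can an isotropic composite come arbitrarily close to the Hashin--Shtrikman bound?

\medskip\noindent{\bf Anisotropic attainability problem}. Which of the tensors giving equality in the Hashin--Shtrikman trace bound are limits of effective tensors?

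\medskip\noindent The first problem is a special case of the second.

Milton \cite{Mil81} showed that the bound is attained if there is enough of the extreme phase. His range was enlarged by Gibiansky and Sigmund \cite{GS} and by Albin, Cherkaev and Nesi \cite{ACN}, who also constructed anisotropic extremal laminates. In the opposite direction, better bounds were found in the plane by Nesi \cite{Nes}, Cherkaev \cite{Che} and Cherkaev and Zhang \cite{CZ}. The planar theory relies on the positivity of the Jacobian of the matrix of electric fields \cite{AN}, which fails in three dimensions \cite{BMN}. Improvements of another kind, which do not locate the threshold of optimality, are given in \cite{TWN,Sil}.

The closest earlier work is that of Liu \cite{Liu10,Liu11}. He expressed attainment as a condition on the Hessian of a scalar potential, and he obtained restrictions on the volume fractions by combining the maximum principle with null Lagrangians. We use this combination too. However, the classical maximum principle needs a harmonic function in an open phase, with boundary values on the interfaces. It therefore applies to a single regular microstructure which attains the bound exactly. Optimality is a statement about sequences, and a limit of effective laws need not be realized by any regular cell (see \cite{Bog}). To our knowledge, the isotropic problem has remained open for $d\ge3$, and the anisotropic one has not been completely solved in any dimension. In this paper we solve both for three phases.

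Let us fix the notation. Let $d\ge2$, $N\ge3$, and let $m_1,\dots,m_N$ be positive numbers with sum one. A {\it microstructure} is a measurable $\mathbb Z^d$-periodic partition of $\RR^d$ with indicator functions $\chi=(\chi_1,\dots,\chi_N)$ such that $\la\chi_k\ra=m_k$. Here $\la\cdot\ra$ is the mean over the unit cube. Phase $k$ has conductivity $\sigma_k>0$, and we assume that
\[
\sigma_1<\sigma_2<\dots<\sigma_N\qquad\mbox{or}\qquad\sigma_1>\sigma_2>\dots>\sigma_N .
\]
The first ordering will give the lower bound and the second the upper bound. The effective tensor is defined by
\[
\xi\cdot\sigma^*(\chi)\xi=\min_{u\ \mathrm{periodic}}\Big\la\sum_k\sigma_k\chi_k\,|\xi+\nabla u|^2\Big\ra .
\]
We denote by $G_m$ the closure of the set of all $\sigma^*(\chi)$. It is the set of all homogenized tensors with volume fractions $m_k$ \cite{All,Mil}.

Put
\begin{equation}\label{beta}
\beta_k:=\sigma_k+(d-1)\sigma_1,\qquad \sigma_\HS:=\Big(\sum_k\frac{m_k}{\beta_k}\Big)^{-1}-(d-1)\sigma_1,
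\end{equation}
and
\begin{equation}\label{rho}
e_k:=\frac1{\beta_k},\qquad \bar e:=\sum_km_ke_k,\qquad\rho_k:=\frac{e_k-e_N}{e_1-e_N}.
\end{equation}
For both orderings, $1=\rho_1>\rho_2>\dots>\rho_N=0$. When $N=3$ we write
\[
\rho:=\rho_2=\frac{d\,\sigma_1(\sigma_3-\sigma_2)}{(\sigma_2+(d-1)\sigma_1)(\sigma_3-\sigma_1)} .
\]
For $S\in G_m$ the matrix $(\sigma_\HS-\sigma_1)(S-\sigma_1I)^{-1}$ is positive definite, and the trace bound \cite{MK,Zhi} reads
\begin{equation}\label{trace}
\tr\big[(\sigma_\HS-\sigma_1)(S-\sigma_1I)^{-1}\big]\le d .
\end{equation}
For isotropic $S$ it says that $\sigma_\HS$ is a lower bound in the first ordering and an upper bound in the second.

\begin{thm}\label{thm1}
Let $N=3$ and $d\ge2$. Then $\sigma_\HS I\in G_m$ if and only if
\begin{equation}\label{threshold}
m_1\ge\rho\,\big(m_2^{1/d}-m_2\big).
\end{equation}
\end{thm}

Since $G_m$ is closed, the Hashin--Shtrikman bound can be strictly improved whenever \eqref{threshold} fails. For example, if $d=3$, $(\sigma_1,\sigma_2,\sigma_3)=(1,2,10)$ and $m_2=1/8$, then the lower bound is optimal exactly when $m_1\ge1/4$. The sufficiency of \eqref{threshold} goes back to \cite{GS,ACN}, and for $d=2$ the threshold appears in \cite{Che}. The new part of Theorem \ref{thm1} is the necessity for $d\ge3$.

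We say that a symmetric matrix $S$ {\it lies on the trace bound} if the matrix in brackets in \eqref{trace} is positive definite and has trace $d$. To such an $S$ we associate
\begin{equation}\label{AS}
F_S:=\bar e\,(\sigma_\HS-\sigma_1)(S-\sigma_1I)^{-1},\qquad A_S:=\frac{F_S-e_NI}{e_1-e_N}.
\end{equation}
Note that $\tr A_S=d\sum_km_k\rho_k<d$. Our main result is the following.

\begin{thm}\label{thm2}
Let $N=3$ and $d\ge2$, and let $S$ lie on the trace bound. Let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $A_S$, and put $\hat\lambda_i:=\min(\lambda_i,\rho)$. Then $S\in G_m$ if and only if all $\lambda_i$ are nonnegative and
\begin{equation}\label{crit}
m_2\le\frac{d-\sum_i\lambda_i}{d-\sum_i\hat\lambda_i}\ \prod_{i=1}^d\frac{\hat\lambda_i}{\rho}.
\end{equation}
\end{thm}

For more phases we obtain a necessary condition which is sharp in a range of parameters.

\begin{thm}\label{thm3}
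Let $N\ge3$ and $d\ge 2$, and let $S$ lie on the trace bound. If $S\in G_m$, then
\begin{equation}\label{detcond}
A_S\ge0\qquad\mbox{and}\qquad\sum_{k=2}^{N-1}m_k\rho_k^d\le\det A_S .
\end{equation}
The converse holds if $A_S\le\rho_{N-1}I$. For $S=\sigma_\HS I$, this last condition means that $\sigma_\HS$ lies between $\sigma_{N-1}$ and $\sigma_N$.
\end{thm}

We now turn to elasticity. Let phase $k$ have the energy $\kappa_k(\tr E)^2+2\mu_k|E^D|^2$ with $\kappa_k,\mu_k>0$, where $E^D$ is the trace-free symmetric part of the matrix $E$. The effective tensor $\CC^*(\chi)$ and the set $G_m$ are defined in the same way as before. We replace \eqref{beta} by
\begin{equation}\label{betael}
\beta_k:=d\kappa_k+2(d-1)\mu_1,\qquad d\kappa_\HS:=\Big(\sum_k\frac{m_k}{\beta_k}\Big)^{-1}-2(d-1)\mu_1,
\end{equation}
and keep the definitions \eqref{rho}. The number $\kappa_\HS$ is the lower bound on the bulk modulus if $\mu_1$ is the smallest shear modulus, and the upper bound if it is the largest.

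\begin{thm}\label{thm4}
Let $N=3$ and $d\ge2$. Suppose that $\kappa_1,\kappa_2,\kappa_3$ is strictly monotone, and that $\mu_1<\min(\mu_2,\mu_3)$ or $\mu_1>\max(\mu_2,\mu_3)$. Then $G_m$ contains an isotropic tensor with bulk modulus $\kappa_\HS$ if and only if \eqref{threshold} holds, with $\rho=\rho_2$ given by \eqref{betael} and \eqref{rho}.
\end{thm}

We do not find the optimal bounds below the threshold, and for $N\ge4$ the problem remains open outside the range of Theorem \ref{thm3}.

Our approach comes from the work of Ammari, Capdeboscq, Kang, Lee, Milton and Zribi \cite{ACKLMZ} on a single elastic inclusion (see also \cite{KM}). They show that equality in a Hashin--Shtrikman trace bound makes the field in the inclusion uniform, and they transfer this information to the Newtonian potential, which must then be quadratic there. We follow the same two steps for a sequence of periodic mixtures. The Hessian of the potential then becomes asymptotically uniform in all the phases but the first.

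In \cite{ACKLMZ} the argument ends with the characterization of ellipsoids. Here its place is taken by two other facts. First, the potentials are asymptotically convex. To see this, we view each first derivative of the potential as the voltage in an auxiliary conductor whose conductivity varies in one matrix entry only. The corresponding component of the field has a sign in such a conductor, in any dimension. Second, we use a variant of \v{S}ver\'ak's quasiconvex functions \cite{Sve}, which yields the anisotropic condition \eqref{crit}.

The plan is as follows. In section 2 we reduce the problems to one about the Newtonian potential and construct the extremal laminates. Theorem \ref{thm1} is proved in section 3, Theorem \ref{thm2} in section 4, and Theorems \ref{thm3} and \ref{thm4} in section 5. The appendix contains the proof of Lemma \ref{realize}.

\section{The Newtonian potential of a microstructure}

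We treat conductivity and elasticity together. For a $d\times d$ matrix $E$, let $E^a$ be its antisymmetric part, and let
\[
Q(E):=(\tr E)^2-\tr(E^2)=\frac{d-1}d(\tr E)^2-|E^D|^2+|E^a|^2 .
\]
If $\psi$ is a periodic vector field of class $H^1$, integration by parts gives
\begin{equation}\label{null}
\la Q(F+\nabla\psi)\ra=Q(F),\qquad\la|\nabla\psi|^2\ra=\la(\dv\psi)^2\ra+2\la|(\nabla\psi)^a|^2\ra .
\end{equation}
Let $W_k(E)=\sigma_k|E|^2$ in conductivity, and let $W_k(E)$ be the energy of phase $k$ in elasticity. In both cases
\begin{equation}\label{transl}
W_k(E)+tQ(E)=\frac{\beta_k}d(\tr E)^2+\gamma_k|E^D|^2+\alpha_k|E^a|^2,
\end{equation}
where $(t,\gamma_k,\alpha_k)$ is equal to $(\sigma_1,\sigma_k-\sigma_1,\sigma_k+\sigma_1)$ and to $(2\mu_1,2\mu_k-2\mu_1,2\mu_1)$, respectively. Thus $\alpha_k>0$, $\gamma_1=0$, and $\gamma_2,\dots,\gamma_N$ are nonzero with a common sign $\eps=\pm1$. We write $W=\sum_k\chi_kW_k$, and likewise $\alpha,\beta,\gamma$. For symmetric $F$, the number
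\[
W^*(\chi,F):=\min_{\psi\ \mathrm{periodic}}\la W(F+\nabla\psi)\ra
\]
is equal to $\tr(F\sigma^*(\chi)F)$ or to $\CC^*(\chi)F:F$.

Let $A$ be a symmetric matrix with $\tr A=d\sum_km_k\rho_k$. The Newtonian potential of $\chi$ is the periodic solution $\varphi$ of
\begin{equation}\label{newton}
\Delta\varphi=d\sum_k\rho_k\chi_k-\tr A .
\end{equation}
We put
\[
H:=A+D^2\varphi,\qquad\delta(\chi,A):=\la(1-\chi_1)|H^D|^2\ra .
\]
Since $\tr H=d\rho_k$ in phase $k$, the number $\delta$ measures how far $H$ is from the uniform value $\rho_kI$ in the phases $k\ge2$. We call $A$ {\it admissible} if $\inf_\chi\delta(\chi,A)=0$.

\begin{prop}\label{defect}
Let $F=e_NI+(e_1-e_N)A$, so that $\tr F=d\bar e$, and put
\[
R(\chi,F):=W^*(\chi,F)+tQ(F)-d\bar e .
\]
There are positive constants $c$ and $C$, depending only on $d$ and the moduli, such that
\[
c\,\delta(\chi,A)\le\eps R(\chi,F)\le C\,\delta(\chi,A).
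\]
\end{prop}

\pf The symmetric field $E=e_NI+(e_1-e_N)H$ is the sum of $F$ and a periodic gradient. It satisfies $\beta\tr E=d$ and $E^D=(e_1-e_N)H^D$. By \eqref{null} and \eqref{transl}, $R$ is the minimum over periodic $\psi$ of
\begin{align}
&\Big\la\frac\beta d(\dv\psi)^2+\gamma|E^D+(\nabla\psi)^D|^2+\alpha|(\nabla\psi)^a|^2\Big\ra\label{form1}\\
&\qquad=\la\gamma|E^D|^2\ra+2\la\gamma E^D:\nabla\psi\ra+\la W(\nabla\psi)\ra .\label{form2}
\end{align}
We have $\la W(\nabla\psi)\ra\ge c\la|\nabla\psi|^2\ra$, by Korn's inequality in the elastic case. So \eqref{form2} gives $|R|\le C\delta$. If $\eps=-1$, the choice $\psi=0$ gives $R\le-c\delta$. If $\eps=1$, then by \eqref{null} the expression \eqref{form1} is at least
\[
c\la|\nabla\psi|^2\ra+c\la(1-\chi_1)|E^D+(\nabla\psi)^D|^2\ra ,
\]
and hence at least a positive constant times $\delta$. \qed

\begin{cor}\label{reduce}
In conductivity, a matrix $S$ lying on the trace bound belongs to $G_m$ if and only if $A_S$ is admissible.
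\end{cor}

\pf Let $g:=\bar e(\sigma_\HS-\sigma_1)=1-d\sigma_1\bar e$, which has the sign $\eps$. For symmetric $F$ with trace $d\bar e$,
\begin{equation}\label{RX}
R(\chi,F)=g\,\big[\tr(FXF)-d\bar e\,\big],\qquad X:=g^{-1}(\sigma^*(\chi)-\sigma_1I).
\end{equation}
Suppose that $\sigma^*(\chi^j)\to S$. Then $X\to F_S^{-1}$, so $R(\chi^j,F_S)\to0$, and $A_S$ is admissible by Proposition \ref{defect}.

Conversely, suppose that $\delta(\chi^j,A_S)\to0$. Along a subsequence $\sigma^*(\chi^j)$ tends to some $S'\in G_m$. Let $X'=g^{-1}(S'-\sigma_1I)$. By \eqref{RX} and Proposition \ref{defect}, $\tr(FX'F)\ge d\bar e$ for all symmetric $F$ with trace $d\bar e$, and equality holds at $F_S$. Hence $X'F_S+F_SX'=2\theta I$ for some number $\theta$. Since $F_S$ is positive definite, $X'=\theta F_S^{-1}$. The equality at $F_S$ gives $\theta=1$, that is, $S'=S$. \qed

We next construct admissible matrices. The laminates below are of the kind used in \cite{GS,ACN,Liu10}. Choose an orthonormal basis in which $A$ is diagonal, and let
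\[
K:=\{B\ \mbox{symmetric}:\ \tr B=d\}.
\]
A {\it splitting} takes part of the mass of an atom $D$ and distributes it between two diagonal matrices which differ in one entry, keeping the barycenter at $D$. A {\it laminate} is a measure obtained from the unit mass at $A$ by finitely many splittings. The following standard lemma is proved in the appendix.

\begin{lem}\label{realize}
Suppose that some laminate gives mass $m_1$ to $K$ and mass $m_k$ to $\rho_kI$ for each $k\ge2$. Then $A$ is admissible.
\end{lem}

Let $D'\le D$ be diagonal matrices with $\tr D<d$. We can split $D$ into the matrix obtained by decreasing one entry to its value in $D'$, and the matrix obtained by increasing that entry until the trace is $d$. We do this for each entry in turn. The successive fractions telescope, so the fraction
\begin{equation}\label{lower}
\frac{d-\tr D}{d-\tr D'}
\end{equation}
of the mass arrives at $D'$, and the rest arrives in $K$. We call this {\it lowering} $D$ to $D'$.

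\begin{lem}\label{suff}
Let $N=3$. If the eigenvalues of $A$ are nonnegative and satisfy \eqref{crit}, then $A$ is admissible.
\end{lem}

\pf Lower $A$ to $\operatorname{diag}(\hat\lambda_i)$, and then split each entry of this matrix between the values $0$ and $\rho$. By \eqref{lower}, the mass at $\rho I$ is now the right-hand side of \eqref{crit}. Keep mass $m_2$ at $\rho I$, and lower to $0$ all the other mass lying outside $K$. The resulting laminate is carried by $K\cup\{\rho I,0\}$. Its barycenter has trace $d(m_1+\rho m_2)$, so $K$ has mass $m_1$ and $0$ has mass $m_3$. Lemma \ref{realize} now applies. \qed

\section{Proof of Theorem \ref{thm1}}

The theorem follows from the next proposition, which holds for any $N$ and is proved at the end of this section.

\begin{prop}\label{convex}
Let $A$ be admissible. Then $A\ge0$, and there are microstructures $\chi^j$, with associated fields $H_j$, and a probability measure $\nu$ on the symmetric matrices with the following properties.
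\begin{itemize}
\item[(i)] $\la f(H_j)\ra\to\int f\,d\nu$ for every continuous $f$ of polynomial growth.
\item[(ii)] $\nu(K)=m_1$, and $\nu(\{\rho_kI\})=m_k$ for $k\ge2$.
\item[(iii)] $\nu$ is carried by the positive semidefinite matrices.
\end{itemize}
\end{prop}

\pfof{Theorem \ref{thm1}} Let $A$ be admissible. The determinant is a null Lagrangian, so $\la\det H_j\ra=\det A$. By (iii), $\det B\ge0$ for $\nu$-almost every $B$. Hence (i) and (ii) give
\begin{equation}\label{detineq}
\det A=\int\det B\,d\nu(B)\ge\sum_{k=2}^{N-1}m_k\rho_k^d .
\end{equation}
For $N=3$ and $S=\sigma_\HS I$ we have $A_S=\lambda I$ with $\lambda=m_1+\rho m_2$. If $S\in G_m$, then Corollary \ref{reduce} and \eqref{detineq} yield $\lambda^d\ge m_2\rho^d$, which is \eqref{threshold}.

Conversely, assume \eqref{threshold}. If $\lambda\le\rho$, then \eqref{crit} is the same as \eqref{threshold}. If $\lambda>\rho$, then \eqref{crit} reads $m_2\le(1-\lambda)/(1-\rho)$, and this holds because $1-\lambda=m_3+(1-\rho)m_2$. In both cases $\lambda I$ is admissible by Lemma \ref{suff}, and $S\in G_m$ by Corollary \ref{reduce}. \qed

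To prove Proposition \ref{convex} we need a sign property of the auxiliary conductors. It comes from the classical positivity of the invariant density of an elliptic operator in nondivergence form (see \cite{BLP}).

\begin{lem}\label{sign}
Let $n$ be a unit vector, let $s\ge0$ be a bounded measurable periodic function, and let $b>0$. Let $z\in H^1_{\rm loc}$ solve
\begin{equation}\label{aux}
\dv\big((I+s\,n\otimes n)\nabla z\big)=0,\qquad z-b\,n\cdot x\ \mbox{ periodic}.
\end{equation}
Then $\p_nz\ge0$ almost everywhere.
\end{lem}

\pf Suppose first that $s$ is smooth. Then $p:=\p_nz$ is smooth and periodic, with mean $b$. Differentiating \eqref{aux} in the direction $n$, we get
\[
\Delta p+\p_n^2(sp)=0 .
\]
This says that $L^*p=0$, where $L:=\Delta+s\,\p_n^2$ acts on the torus. The operator $L$ has index zero, and by the strong maximum principle its kernel consists of the constants. So $p$ spans the kernel of $L^*$, and $Lu=f$ is solvable for every smooth $f$ with $\la fp\ra=0$. If $p$ took both signs, we could choose such an $f$ to be strictly positive. This is impossible, since $Lu\le0$ at a maximum point of $u$. Hence $p\ge0$.

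In general, let $s_i$ be mollifications of $s$ converging almost everywhere, and let $z_i$ be the corresponding solutions. The energy estimate gives
\[
\|\nabla(z_i-z)\|_{L^2}\le\|(s_i-s)\p_nz\|_{L^2}\to0,
\]
and the lemma follows. \qed

\pfof{Proposition \ref{convex}} Fix a microstructure $\chi$ and a unit vector $n$. Write $\delta=\delta(\chi,A)$ and
\[
a:=n\cdot Hn,\qquad\bar a:=n\cdot An,\qquad a_0:=\sum_k\rho_k\chi_k,\qquad w:=d-\tr H=d(1-a_0).
\]
Then $0\le w\le d$, and $w=0$ in phase 1. Since $a-a_0=n\cdot H^Dn$, we have
\begin{equation}\label{small}
\la(1-\chi_1)(a-a_0)^2\ra\le\delta .
\end{equation}

We first show that $\bar a\ge0$. Since $w=d-\tr A-\Delta\varphi$,
\[
\bar a\,(d-\tr A)-\la|\nabla\p_n\varphi|^2\ra=\la aw\ra\ge\la(a-a_0)w\ra\ge-d\,\delta^{1/2}.
\]
Here $d-\tr A>0$, and $\delta$ can be made arbitrarily small. Thus $\bar a\ge0$ for every $n$, that is, $A\ge0$.

For $\eta>0$ we now define
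\[
s:=\frac w{a_0+\eta},\qquad v:=(\bar a+\eta)\,n\cdot x+\p_n\varphi .
\]
Then $0\le s\le(1-\chi_1)d/\eta$, $\p_nv=a+\eta$, and $\Delta v=-\p_nw$. Since $w=s\,\p_nv-s(a-a_0)$, we obtain
\[
\dv\big((I+s\,n\otimes n)\nabla v\big)=\dv\big(s(a-a_0)n\big).
\]
Let $z$ solve \eqref{aux} with $b=\bar a+\eta$. The difference $u=v-z$ is periodic, and
\[
\la|\nabla u|^2\ra+\la s(\p_nu)^2\ra=\la s(a-a_0)\p_nu\ra\le\tfrac14\la s(a-a_0)^2\ra+\la s(\p_nu)^2\ra .
\]
By \eqref{small}, $\la|\nabla u|^2\ra\le d\delta/(4\eta)$. By Lemma \ref{sign}, $a+\eta=\p_nz+\p_nu\ge\p_nu$. The negative part of $a$ therefore satisfies
\begin{equation}\label{stable}
\|(n\cdot Hn)_-\|_{L^2}\le\eta+\Big(\frac{d\,\delta}{4\eta}\Big)^{1/2}\qquad\mbox{for every }\eta>0 .
\end{equation}

Choose $\chi^j$ with $\delta(\chi^j,A)\to0$. The right-hand side of \eqref{newton} is bounded, so by the Calder\'on--Zygmund inequality $H_j$ is bounded in $L^q$ for every $q<\infty$. A subsequence of the distributions of $H_j$ thus converges to a measure $\nu$ in the sense of (i).

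The distance from $H_j$ to $K\cup\{\rho_2I,\dots,\rho_NI\}$ tends to zero in $L^2$, and $\tr H_j$ takes the value $d\rho_k$ on a set of measure $m_k$. This proves (ii). By \eqref{stable}, for each $n$ we have $n\cdot Bn\ge0$ for $\nu$-almost every $B$. Letting $n$ run through a countable dense set, we obtain (iii). \qed

\section{Proof of Theorem \ref{thm2}}

For a symmetric matrix $P$, let $\det_+P$ be equal to $\det P$ if $P\ge0$, and to zero otherwise. This is a continuous function. Given $1\le r<d$, we denote by $B'$ and $B''$ the diagonal blocks of sizes $r$ and $d-r$ of a matrix $B$, in a fixed orthonormal basis. We use two lemmas, whose proofs follow that of the theorem.

\begin{lem}\label{qc}
Let $M$ be a symmetric $r\times r$ matrix, let $h\in\RR$, and put
\[
f(B):=(\tr B''-h)_+\,{\det}_+(B'-M).
\]
Suppose that $A'-M$ is positive definite and that $\tr A''\ge h$. Then
\[
\la f(A+D^2\varphi)\ra\ge f(A)
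\]
for every periodic $\varphi\in W^{2,d}_{\rm loc}$.
\end{lem}

\begin{lem}\label{matrix}
Let $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_r)$ be positive definite, and let $\tau>0$. Put
\[
M:=\operatorname{diag}\Big(\frac{\lambda_i^2}{\lambda_i+\tau}\Big),\qquad c_0:=\frac1\tau\prod_{i=1}^r\Big(1+\frac{\lambda_i}\tau\Big).
\]
Then $\Lambda-M$ is positive definite, $c_0\det(\Lambda-M)=\tau^{-1}\det\Lambda$, and
\begin{equation}\label{matineq}
c_0\,(\tau+\tr\Lambda-\tr P)_+\,{\det}_+(P-M)\le\det P\qquad\mbox{for all }P\ge0 .
\end{equation}
\end{lem}

\pfof{Theorem \ref{thm2}} Sufficiency follows from Lemma \ref{suff} and Corollary \ref{reduce}. For necessity, let $A=A_S$ be admissible, and let $\nu$ be given by Proposition \ref{convex}. We have $A\ge0$, and \eqref{detineq} shows that all $\lambda_i$ are positive. Take a basis of eigenvectors of $A$ such that $\lambda_i<\rho$ exactly when $i\le r$.

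If $r=d$, then \eqref{crit} is \eqref{detineq}. If $r=0$, then \eqref{crit} holds because $d-\tr A=d(m_3+(1-\rho)m_2)$. So let $1\le r<d$, and put
\[
h:=(d-r)\rho,\qquad\tau:=d-h-\tr A'=d-\sum_i\hat\lambda_i>0 .
\]
Let $M$ and $c_0$ be given by Lemma \ref{matrix} with $\Lambda=A'$, and let $f$ be as in Lemma \ref{qc}. We consider
\[
\Phi(B):=\det B'-c_0f(B).
\]
We have $\Phi(0)=0$ and $\Phi(\rho I)=\rho^r$. If $B\in K$ and $B\ge0$, then
\[
\tr B''-h=\tau+\tr A'-\tr B',
\]
so $\Phi(B)\ge0$ by \eqref{matineq}. It follows from (ii) and (iii) that $\int\Phi\,d\nu\ge m_2\rho^r$.

On the other hand, the minor $\det B'$ is a null Lagrangian. Hence (i) and Lemma \ref{qc} give
\[
\int\Phi\,d\nu\le\Phi(A)=\det A'\,\Big(1-\frac{\tr A''-h}\tau\Big)=\det A'\ \frac{d-\tr A}{\tau}.
\]
These two inequalities together are \eqref{crit}. \qed

\pfof{Lemma \ref{qc}} When $r=d-1$ the lemma can be deduced from the theorem of \v{S}ver\'ak \cite{Sve}. In general we apply his argument with the area formula in the first $r$ variables only. Write the points of $\RR^d$ as $(x,y)\in\RR^r\times\RR^{d-r}$, and put $P:=A'-M$ and $b:=\tr A''-h\ge0$. We first prove that
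\begin{equation}\label{qccomp}
\int_{\RR^d}\big[f(A+D^2\psi)-f(A)\big]\ge0\qquad\mbox{for all }\psi\in C_c^\infty(\RR^d).
\end{equation}

Choose open balls $X$ and $Y$ such that $\psi$ is supported in $X\times Y$. For $p\in\RR^r$ let
\[
g(p,y):=\min_x\Big\{\tfrac12Px\cdot x-p\cdot x+\psi(x,y)\Big\},
\]
and let $q(p,y)$ be the largest value of $\Delta_y\psi(x,y)$ over the minimizers $x$. The function $q$ is bounded and upper semicontinuous. Let $y_1,\dots,y_{d-r}$ be an orthonormal basis of $\RR^{d-r}$. Using a minimizer for $(p,y)$ as a competitor at the points $(p,y\pm\theta y_i)$, we get
\[
\sum_i\big[g(p,y+\theta y_i)+g(p,y-\theta y_i)-2g(p,y)\big]\le\theta^2q(p,y)+C\theta^3
\]
for $\theta>0$. The function $g(p,\cdot)$ is constant outside a compact subset of $Y$. So for small $\theta$ the left-hand side has integral zero over $Y$. Letting $\theta\to0$, we find that
\begin{equation}\label{qpos}
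\int_Yq(p,y)\,dy\ge0\qquad\mbox{for every }p .
\end{equation}

Now fix $y$, and let $p\in PX$. Every minimizer $x$ satisfies
\[
Px+\nabla_x\psi=p,\qquad P+D_x^2\psi\ge0 .
\]
It lies in $X$, since otherwise $\nabla_x\psi=0$ and $x=P^{-1}p\in X$. We apply the area formula to the map $x\mapsto Px+\nabla_x\psi$ on the subset of $X$ where $P+D_x^2\psi\ge0$. This gives
\[
\int_X(b+\Delta_y\psi)_+\,{\det}_+(P+D_x^2\psi)\,dx\ge\int_{PX}\big(b+q(p,y)\big)\,dp .
\]
Integrating over $Y$ and using \eqref{qpos}, we obtain
\[
\int_{X\times Y}f(A+D^2\psi)\ge b\det P\,|X|\,|Y|,
\]
which is \eqref{qccomp}.

If $\varphi$ is smooth and periodic, apply \eqref{qccomp} to $\psi=\theta^2\zeta\,\varphi(\cdot/\theta)$, where $0\le\zeta\le1$ is a cutoff function. Let $\theta\to0$, and then let $\zeta$ increase to the indicator function of a ball. This proves the lemma for smooth $\varphi$. The general case follows by density, since $f$ is continuous and $|f(B)|\le C(1+|B|^d)$. \qed

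\pfof{Lemma \ref{matrix}} Let $M_i$ be the diagonal entries of $M$. The first two assertions follow from $\lambda_i-M_i=\lambda_i\tau/(\lambda_i+\tau)$. In \eqref{matineq} we may assume that $Z:=P-M$ is positive definite and that $\tr P<\tau+\tr\Lambda$.

For $J\subset\{1,\dots,r\}$, let $Z_J$ be obtained from $Z$ by deleting the rows and columns with indices in $J$. The inequalities of Fischer and Hadamard give $\det Z\le\det Z_J\prod_{i\in J}Z_{ii}$. Therefore
\begin{equation}\label{fischer}
\det P=\sum_J\det Z_J\prod_{i\in J}M_i\ \ge\ \det Z\ \prod_{i=1}^r\Big(1+\frac{M_i}{Z_{ii}}\Big).
\end{equation}
The function
\[
(z_1,\dots,z_r)\mapsto\sum_i\log\Big(1+\frac{M_i}{z_i}\Big)-\log\Big(\tau+\tr\Lambda-\tr M-\sum_iz_i\Big)
\]
is convex on the set where all $z_i$ and the argument of the last logarithm are positive. At $z_i=\lambda_i-M_i$ its partial derivatives are
\[
\frac1{\lambda_i}-\frac1{\lambda_i-M_i}+\frac1\tau=0,
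\]
and its value is $\log c_0$. This is therefore its minimum. Taking $z_i=Z_{ii}$ and using \eqref{fischer}, we arrive at \eqref{matineq}. \qed

\section{Proofs of Theorems \ref{thm3} and \ref{thm4}}

\pfof{Theorem \ref{thm3}} Necessity follows from Corollary \ref{reduce}, Proposition \ref{convex} and \eqref{detineq}.

Conversely, suppose that $A=A_S$ satisfies \eqref{detcond} and $A\le\rho_{N-1}I$. For each $k$ with $2\le k\le N-1$, take the portion $m_k\rho_k^d/\det A$ of the unit mass at $A$. These portions add up to at most one by \eqref{detcond}. In the $k$th portion, split each entry between $0$ and $\rho_k$. This puts mass $m_k$ at $\rho_kI$. Lower all the remaining mass to $0$. As in Lemma \ref{suff}, the trace of the barycenter shows that $K$ has mass $m_1$, and so $0$ has mass $m_N$. Thus $S\in G_m$ by Lemma \ref{realize} and Corollary \ref{reduce}.

Finally, if $S=\sigma_\HS I$, then $F_S=\bar eI$. So $A_S\le\rho_{N-1}I$ means that $\bar e$ lies between $e_{N-1}$ and $e_N$, which is the stated condition on $\sigma_\HS$. \qed

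\pfof{Theorem \ref{thm4}} Apart from Corollary \ref{reduce}, sections 2 and 3 apply to elasticity without change. In particular, the proof of Theorem \ref{thm1} shows that $A=(m_1+\rho m_2)I$ is admissible if and only if \eqref{threshold} holds. For this $A$ we have $F=\bar eI$ and
\[
R(\chi,F)=\bar e^{\,2}\big(\CC^*(\chi)I:I-d^2\kappa_\HS\big).
\]
By Proposition \ref{defect}, \eqref{threshold} is therefore equivalent to the existence of $\CC\in G_m$ with $\CC I:I=d^2\kappa_\HS$. This proves necessity.

Suppose that \eqref{threshold} holds, and take such a $\CC$. It remains to produce an isotropic one. By Proposition \ref{defect}, the function $\CC F:F+2\mu_1Q(F)$ has an extremum at $\bar eI$ among the symmetric matrices $F$ with trace $d\bar e$. Hence $\CC I$ is a multiple of $I$, and the compact set
\[
\mathcal S:=\{\CC\in G_m:\ \CC I=d\kappa_\HS I\}
\]
is not empty. The set $G_m$ is invariant under orthogonal transformations and closed under lamination \cite{All,Mil}. The same is true of $\mathcal S$, because the uniform strain $I$ is in equilibrium in any mixture of tensors from $\mathcal S$.

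Let $\CC$ minimize the trace on $\mathcal S$, and let $\CC'$ be its image under an orthogonal transformation. Laminate $\CC$ and $\CC'$ in equal proportions with normal $n$. The result belongs to $\mathcal S$ and is at most $(\CC+\CC')/2$. By the minimality of the trace it is equal to $(\CC+\CC')/2$. So every uniform strain $E$ is in equilibrium in the laminate, which means that $((\CC-\CC')E)n=0$. Since $E$ and $n$ are arbitrary, $\CC=\CC'$. Thus $\CC$ is isotropic, and its bulk modulus is $\kappa_\HS$. \qed

\appendix
\section{Proof of Lemma \ref{realize}}

\pf Let the laminate have atoms $D_i$ with masses $\theta_i$. We claim that for each $\eta>0$ there is $\psi\in W^{2,\infty}$, compactly supported in the open unit cube, such that $A+D^2\psi=D_i$ on disjoint open sets of measure $\theta_i+O(\eta)$. Moreover, $D^2\psi$ is bounded independently of $\eta$.

We argue by induction on the number of splittings, starting from $\psi=0$. Suppose that a mass $\theta$ at $D$ is split according to $D=\tau D'+(1-\tau)D''$, where $D'-D''=b\,n\otimes n$. Using a hyperplane, cut off from the open set corresponding to $D$ an open subset $U$ of measure $\theta+O(\eta)$. Let $h$ be a $1$-periodic $C^{1,1}$ function with $h''=(1-\tau)b$ on $(0,\tau)$ and $h''=-\tau b$ on $(\tau,1)$. Let $\zeta\in C_c^\infty(U)$ satisfy $0\le\zeta\le1$, with $\zeta=1$ on an open set of measure at least $|U|-\eta$. We add
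\[
\ell^2\zeta(x)\,h(n\cdot x/\ell)
\]
to $\psi$. For small $\ell>0$ the Hessian of this term is bounded by $|b|+1$. The new field is equal to $D'$ and to $D''$ on open subsets of $U$ of measures $\tau\theta+O(\eta)$ and $(1-\tau)\theta+O(\eta)$. This proves the claim.

Extend $\psi$ periodically. Put phase 1 on the sets where $D_i\in K$, and phase $k\ge2$ on the set where $D_i=\rho_kI$. After assigning or reassigning a set of measure $O(\eta)$, we obtain a microstructure $\chi$ with the exact volume fractions. Its potential $\varphi$ satisfies
\[
\|D^2(\varphi-\psi)\|_{L^2}=\|\Delta(\varphi-\psi)\|_{L^2}=O(\eta^{1/2}).
\]
The bounded field $(1-\chi_1)(A+D^2\psi)^D$ vanishes outside a set of measure $O(\eta)$. Hence $\delta(\chi,A)=O(\eta)$, and $A$ is admissible. \qed

\end{document}
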